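# On the periodic potentials that admit a polynomial integral

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find all irreducible complex-valued analytic potentials on a flat torus, of any dimension, for which the classical Hamiltonian has an additional integral polynomial in the momenta. They are the elliptic Calogero–Moser potentials of Weyl groups and their trigonometric, Toda and mixed limits.

The known integrable systems with a periodic potential in Euclidean space are attached to root systems. They are the Calogero–Moser systems, the generalized Toda chains, and systems intermediate between the two (see the reviews [OP 1981], [Os 2007]). Whether there are any others is an old question.

We show that in classical mechanics there are none. We assume only one additional polynomial integral, of any degree. Nothing is assumed about its leading form, or about the shape or symmetry of the potential.

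The starting point is the functional equation
$$\sum_{i<j}c_{ij}\,f_i(\langle a_i,x\rangle)\,f_j(\langle a_j,x\rangle)=\sum_l\varphi_l(\langle b_l,x\rangle).\tag{1}$$
For three directions at $120^\circ$ in a plane, this is the equation $(f+g+h)^2=F+G+H$ solved by Buchstaber and Perelomov [BP 1996]. From their paper we take the idea of removing the unknown right side by differentiation, and then expressing one unknown function through the others.

**1.** Earlier classifications prescribe the form of the system.

For finite sums of exponentials, integrability was tied to affine Dynkin diagrams by Adler and van Moerbeke [AM 1982] and by Kozlov and Treshchev [KT 1989]; see also [Co 2017]. For commuting operators whose symbols are the invariants of a classical Weyl group, the invariant potentials were found in [OOS 1994], and further cases were settled in [OO 2003] and [Os 2007]. Oshima [Os 2007] conjectured that in type $B_n$ every such system is elliptic or a degeneration of an elliptic one. Symmetry with respect to a polar hyperplane was observed for commuting operators in [Oc 1996] and [Ta 2004].

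Our theorem proves the analogue of Oshima's conjecture for classical periodic systems, with no root system given in advance. We do not treat quantum systems or non-periodic potentials. The Fourier method of this section follows [Bi 1987], [KT 1988] and [DKT 2012].

Let $\mathbb T=\mathbb R^d/\Lambda$ with $d\ge2$, and let
$$H=\tfrac12\langle p,p\rangle+V(x),\qquad V=\sum\hat V(k)e^{i\langle k,x\rangle},$$
where $V$ is a real-analytic function on $\mathbb T$ with complex values. After a rescaling and an imaginary shift of $x$, the Toda potentials and the trigonometric and elliptic Calogero–Moser potentials all belong to this class.

The *spectrum* of $V$ is $\Sigma=\{k\ne0:\hat V(k)\neq0\}$. We assume throughout that $V$ is *irreducible*: $\Sigma$ is not contained in $E\cup E^\perp$ for any subspace $0\ne E\ne\mathbb R^d$. Otherwise $H$ is a sum of two independent Hamiltonians.

An *integral* is a polynomial in $p$, with smooth coefficients on $\mathbb T$, that Poisson commutes with $H$. It is *nontrivial* if it is not a polynomial in $H$. Its even and odd parts in $p$ are again integrals. So we may write $F=F_0+F_1+\cdots$, with $F_r$ homogeneous of degree $n-2r$ and
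$$\langle p,\partial_x\rangle F_r=\langle\nabla V,\partial_p\rangle F_{r-1},\qquad F_{-1}=0.\tag{2}$$
Taking Fourier coefficients, we see that $F_0$ does not depend on $x$.

Let $\|f\|=\sum|\hat f(k)|w(k)$, where $w$ is a submultiplicative weight with $w(0)=1$. Multiplication by $\langle k,p\rangle$ is bounded below on polynomials of bounded degree, uniformly in $k\ne0$. Hence
$$\|F_r\|\le|\hat F_r(0)|+C\,\|\nabla V\|\,\|F_{r-1}\|,\tag{3}$$
with $C$ depending only on $n$ and $\Lambda$. In particular $F$ is analytic.

Subtracting powers of $H$ from a nontrivial integral, we obtain an integral $F$ for which $F_0$ is not a multiple of a power of $\langle p,p\rangle$. We fix such an $F$. Write $\partial_k=\langle k,\partial_p\rangle$, and let $Z$ be the cone of all $k\in\mathbb R^d$ such that
$$\partial_kF_0=\langle k,p\rangle P_k(p)$$
for a polynomial $P_k$. This polynomial depends only on the line $\mathbb Rk$. Equation (2) with $r=1$ gives $\Sigma\subset Z$.

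**Lemma 1.** *The cone $Z$ is a finite union of lines. If $k_1,\dots,k_m$ span distinct lines of $Z$ in one plane, and $\sum\lambda_jP_{k_j}=0$ with $\sum\lambda_j=0$, then all $\lambda_j$ vanish.*

**Proof.** Call a subspace $E$ of dimension at least two *round* if $F_0$ is invariant under $SO(E)$. Then $\nabla_EF_0=\lambda\,p_E$ with an $SO(E)$-invariant polynomial $\lambda$.

No round subspace exists. Indeed, let $E$ be a maximal one. Since $E\ne\mathbb R^d$, irreducibility gives $k=k_E+k'\in\Sigma$ with $k'\perp E$ and both parts nonzero. The $SO(E)$-invariant polynomial $\partial_{k'}F_0-\lambda\langle k',p\rangle$ vanishes on $k^\perp$. It therefore vanishes on infinitely many hyperplanes, and is zero. So $E+\mathbb Rk'$ is round, a contradiction.

Suppose $Z$ contains infinitely many lines. Let $E$ be a minimal subspace containing infinitely many of them, and let $e=\dim E$. Choose an infinite sequence $k_1,k_2,\dots$ in $Z\cap E$ of which any $e$ are independent.

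On an intersection of $e-1$ hyperplanes $k_i^\perp$, the vectors $p_E$ and $\nabla_EF_0$ lie on one line, so $p_E\wedge\nabla_EF_0=0$ there. A polynomial vanishing on infinitely many hyperplanes is zero. By descending induction on the number of intersected hyperplanes, $p_E\wedge\nabla_EF_0$ vanishes identically. So $E$ is round, which is impossible.

Finally, in the given plane,
$$P_{k_j}-P_{k_1}=\frac{(k_j\wedge k_1)(\nabla F_0\wedge p)}{\langle k_j,p\rangle\langle k_1,p\rangle}.$$
The numerator is nonzero because the plane is not round, and the functions $1/\langle k_j,p\rangle$ are linearly independent. ∎

Thus
$$V=\text{const}+\sum_jv_j(\langle a_j,x\rangle),\qquad F_1=c(p)+\sum_jP_{a_j}(p)\,v_j(\langle a_j,x\rangle).\tag{4}$$
Here the $a_j$ are pairwise non-parallel real unit vectors, and the $v_j$ are nonzero periodic functions with mean zero. Let $f_j$ be the primitive of $v_j$ with mean zero.

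**Lemma 2.** *The functions $f_j$ satisfy* (1)*, where the $b_l$ span the lines of $Z$ and*
$$c_{ij}=\frac{\langle a_i,a_j\rangle}{1-\langle a_i,a_j\rangle^2}.$$

**Proof.** Let $k\notin Z$. Take the $k$-th Fourier coefficient of (2) with $r=2$, and restrict it to $p\in k^\perp$. This gives
$$\sum_{k_1+k_2=k}\hat V(k_1)\hat V(k_2)\,\partial_{k_1}P_{k_2}=0,$$
a finite sum over non-parallel $k_1,k_2\in\Sigma$. On $k^\perp$ we have
$$\partial_{k_1}P_{k_2}+\partial_{k_2}P_{k_1}=-\frac{\langle k_1,k_2\rangle}{\langle k_1,p\rangle^2}\,\partial_kF_0,$$
and $\partial_kF_0$ does not vanish identically there.

Also $\langle k_1,p\rangle^2=|k_1\wedge k_2|^2|k|^{-2}\langle e,p\rangle^2$, where $e\perp k$ is a unit vector in the plane of $k_1,k_2$. The functions $\langle e,p\rangle^{-2}$ belonging to different planes are linearly independent. Hence
$$\sum_{k_1+k_2=k}\hat V(k_1)\hat V(k_2)\frac{\langle k_1,k_2\rangle}{|k_1\wedge k_2|^2}=0.$$
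This says that the left side of (1) has no frequencies outside $Z$. ∎

**2.** We now state the result.

**Definition 3.** A *mirror* is a hyperplane $M=\{\ell_M=0\}$ in $\mathbb C^d$, where $\ell_M=\langle a,x\rangle-\xi$ with a real unit vector $a$ and $\xi\in\mathbb C$. Let $s_M$ be the orthogonal reflection in $M$. A meromorphic function $V$ is *reflective* if its poles lie on mirrors and, for each polar mirror $M$, its polar part is $c_M\ell_M^{-2}$ with constant $c_M$ and $V\circ s_M=V$.

For a real vector $\alpha\ne0$, let $s_\alpha$ be the reflection in $\alpha^\perp$, and put $\alpha^\vee=2\alpha/\langle\alpha,\alpha\rangle$.

**Theorem.** *The Hamiltonian $H$ with an irreducible potential $V$ has a nontrivial integral if and only if $V$ extends to a reflective function on $\mathbb C^d$ of one of the following two types.*

(E) *$V$ is a finite sum of elliptic functions of real linear forms.*

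(T) *All periods of $V$ are real, and*
$$V=\text{const}+\sum_Mc_M\ell_M^{-2}+\sum_{\alpha\in\mathcal B}\left(g_\alpha e^{i\langle\alpha,x\rangle}+g'_\alpha e^{i\langle\alpha,x\rangle/2}\right),\tag{5}$$
*where $\mathcal B\subset\mathbb R^d\setminus\{0\}$ is finite, $g_\alpha\ne0$, and for all $\alpha,\beta\in\mathcal B$*
$$\langle\alpha,\beta\rangle\le0\ \ (\alpha\ne\beta),\qquad V(x+2\pi\alpha^\vee)=V(x).$$

*In both cases the linear parts of the $s_M$, together with the $s_\alpha$, generate an irreducible Weyl group $W$. All integrals commute, and their leading forms are exactly the homogeneous $W$-invariants. Every potential of type* (T) *is, up to a constant, a limit of potentials of type* (E).

In particular, one nontrivial integral implies complete integrability.

Type (E) includes the elliptic systems of [OP 1981], their twisted versions, Inozemtsev's system, and the special $B_2$ family of [OOS 1994]. In Section 3, type (T) is encoded by a finite or affine Dynkin diagram whose vertices carry either poles or exponentials. Poles alone give the Sutherland systems. Exponentials alone give the Toda chains of [Bo 1976], with possible half-frequency terms.

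**Proof.** This section proves necessity, in several steps. Sufficiency is proved in Section 3.

**Lemma 4.** *The functions $f_j$ extend meromorphically to $\mathbb C$. In particular, the $v_j$ are meromorphic and have zero residues.*

**Proof.** Let $c<1$ be the largest of the numbers $|\langle a_i,a_j\rangle|$, $i\ne j$. It suffices to show that if all $f_j$ are meromorphic for $|\operatorname{Im}z|<\rho$, then $f_1$ is meromorphic for $|\operatorname{Im}z|<\rho/c$.

Put $x=za_1+x'$ with $x'\perp a_1$. All our functions are periodic in $x'$, since $a_1$ is parallel to a vector of the dual lattice. The left side of (1) is $f_1(z)G+R$, where $G=\sum_{j>1}c_{1j}f_j$ and $R$ does not contain $f_1$. Both $G$ and $R$ are meromorphic near every point $z$ of the larger strip, for small $\operatorname{Im}x'$. For any vectors $e_l\perp b_l$,
$$\prod_l\langle e_l,\partial_x\rangle\,(f_1G+R)=0.\tag{6}$$

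Suppose $f_1$ has been continued meromorphically along a path up to, but not including, a point $z_0$ of the larger strip. Identity (6) persists along the path. For a small generic $y'$, the functions $G$ and $R$ are holomorphic near the torus $z=z_0$, $\operatorname{Im}x'=y'$. Let $G_\kappa(z)$ and $R_\kappa(z)$ be their Fourier coefficients in $x'$ on this torus.

By irreducibility some $c_{1j}$ is nonzero, so $G_\kappa\not\equiv0$ for some $\kappa\neq0$. Choose each $e_l$ not orthogonal to the plane of $a_1$ and $\kappa$. Then (6) becomes a nontrivial linear differential equation with constant coefficients for $\chi=G_\kappa f_1+R_\kappa$. So $\chi$ is entire, and $f_1=(\chi-R_\kappa)/G_\kappa$ continues $f_1$ to $z_0$. The monodromy theorem completes the proof. ∎

The integral $F$ continues analytically along every path avoiding the poles of $V$. Indeed, (2) gives $F_r(x,p)$ by integration along the line through $x$ in the direction $p$, and finitely many such values determine the polynomial $F_r(x,\cdot)$. By induction on $r$, a germ of $F$ extends to every ball in which $V$ is holomorphic.

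Next we single out one direction $a=\pm a_j$. Write
$$x=za+x',\quad p=p_1a+p',\quad k=k_1a+k',\quad V=v(z)+U(z,x'),$$
where $v$ is the corresponding term of (4). Let $\sigma=s_a$. On the level $H=h$ we have $p_1^2=Q$, where
$$Q=Q_0-2V,\qquad Q_0=2h-\langle p',p'\rangle.$$
Hence $F=A+p_1B$ there, with $A$ and $B$ polynomial in $(p',h)$. Put
$$Y=\langle p',\partial_{x'}\rangle-\langle\partial_{x'}U,\partial_{p'}\rangle.$$
Then $YQ=0$, and the conservation of $F$ reads
$$A_z=-YB,\qquad QB_z+\tfrac12Q_zB=-YA.\tag{7}$$
Equivalently, $\Phi_\pm=A\pm\sqrt Q\,B$ is constant along the solutions of
$$\frac{dx'}{dz}=\pm\frac{p'}{\sqrt Q},\qquad\frac{dp'}{dz}=\mp\frac{\partial_{x'}U}{\sqrt Q}.\tag{8}$$

Give $h$ degree two. Let $A_r$ and $B_r$ be the components of $A$ and $B$ of degrees $n-2r$ and $n-1-2r$. The absolute value of a polynomial will mean a norm of its coefficient vector.

After a complex shift of the origin, we shall always assume that $U$ is holomorphic near the real torus, with Fourier coefficients $\hat U(k)$. By irreducibility, $\hat U(k)\ne0$ for some $k$ with $k_1\ne0$ and $k'\neq0$.

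**Lemma 5.** *We have $B_0=0$ if and only if $F_0\circ\sigma=F_0$. In this case, for $\kappa\ne0$, the coefficient of $e^{i\langle\kappa,x'\rangle}$ in $2p_1B_1$, with $p_1^2=Q_0$, is*
$$\sum_{k\in Z,\ k'=\kappa,\ k_1>0}\left(\hat U(k)e^{ik_1z}-\hat U(\sigma k)e^{-ik_1z}\right)(P_k-P_{\sigma k}).$$
*The polynomials $P_k-P_{\sigma k}$ in this sum are linearly independent. Consequently, for all $k$ with $k'\ne0$,*
$$\left|\hat U(k)e^{ik_1z}-\hat U(\sigma k)e^{-ik_1z}\right|\le C\max_{x'\ \mathrm{real}}|B_1(z,x')|.\tag{9}$$

**Proof.** With $p_1^2=Q_0$, the polynomial $p_1B_0$ is the part of $F_0$ odd in $p_1$. If it vanishes, then $p_1B_1$ is the odd part of $F_1$, and $P_k\circ\sigma=P_{\sigma k}$. The formula follows from (4), and the independence from Lemma 1. The constant in (9) is uniform because $Z$ has finitely many lines. ∎

**Lemma 6.** *The function $V$ is reflective. The form $F_0$ is invariant under the linear part of $s_M$ for every polar mirror $M$. The integral $F$ is single-valued outside these mirrors.*

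**Proof.** Put the origin at a generic point of $M$, so that $v\sim gz^{-q}$. By Lemma 4, $q\ge2$. Take any branch of $F$.

Start a solution of (8) at a small $z$ on a fixed ray, with $x'$ small and $|p'|,|h|\le1$. Follow it to a fixed small point of the ray. The right sides of (8) are $O(|z|^{q/2})$, so the endpoint stays in a compact set. Hence $\Phi_\pm$ are bounded as $z\to0$, and $B=O(|z|^{q/2})$.

It follows that $B_0=0$ and $B_1(0,x')=0$. By Lemma 5, $\hat U(k)=\hat U(\sigma k)$ for all $k$, so $U$ is even in $z$. The same lemma shows that $B_1$ is odd in $z$ and that $\partial_zB_1(0,\cdot)\not\equiv0$. Therefore $q=2$.

Now $Q^{-1/2}=z\omega$, where $\omega$ is holomorphic and nonzero at $z=0$. So (8) is holomorphic at $z=0$, and so are $\Phi_\pm$, $A$ and $B$. Thus every branch of $F$ has trivial monodromy around $M$, and $F$ is single-valued.

It remains to prove that $v$ is even. Suppose its lowest odd term is $cz^m$, where $m\ge1$. The odd part of $\omega$ then begins with $-\frac c{2g}\omega(0)z^{m+2}$. Since $\partial_z\Phi_\pm=\mp z\omega Y\Phi_\pm$ and $Y$ is even in $z$, the odd parts of $\Phi_\pm$ are $O(z^{m+4})$. From $B=\frac12z\omega(\Phi_+-\Phi_-)$, the even part of $B$ is
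$$-\frac c{2g}\,z^{m+3}\,\partial_zB(0,x')+O(z^{m+5}).$$
Its component of degree $n-3$ vanishes, because $B_1$ is odd. As $\partial_zB_1(0,\cdot)\not\equiv0$, we get $c=0$. ∎

**Corollary 7.** *Either all $v_j$ are elliptic, or all periods of $V$ are real and the poles of each $v_j$ lie on one horizontal line.*

**Proof.** A shift by a period $\tau$ of $V$ changes each term of (4) by a constant. If $\langle a_j,\tau\rangle$ is not real, then $v_j'$ is a nonconstant elliptic function. So $v_j$ has a pole, and being even about all its poles, it is elliptic.

If some $v_j$ has two poles on different horizontal lines, the product of the two reflections is a non-real period in $\mathbb Ca_j$. Hence every $v_i$ with $\langle a_i,a_j\rangle\ne0$ is elliptic. By irreducibility, all $v_i$ are then elliptic. ∎

The first alternative is type (E), so from now on we assume the second. Each $v_j$ is then the sum of its polar parts, which decays exponentially as $|\operatorname{Im}z|\to\infty$, and of an entire periodic function.

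Call $a=\pm a_j$ an *end* if this entire function, written in the variable $z=\langle a,x\rangle$, contains a term $e^{isz}$ with $s>0$. Let $v_a^+$ be the sum of all such terms.

For a given end $a$, we can shift the origin so that $V$ and $F$ are holomorphic in a tube
$$\operatorname{Im}z<\eta,\qquad|\operatorname{Im}x'|<\eta,\qquad\eta>0.$$
In this tube $v=v_a^++O(1)$ as $\operatorname{Im}z\to-\infty$. The frequencies of $U$ with $k_1>0$ come only from the other ends $b$ with $\langle a,b\rangle>0$.

**Lemma 8.** *Two distinct ends cannot form an acute angle.*

**Proof.** Suppose they can. Let $K_b(t)$ be the maximum of $|v_b^+|$ on the line $\operatorname{Im}z=-t$. Among the ends that form an acute angle with another end, choose $a$ such that $K_a(t)$ is the largest for all $t$ in a set of infinite measure.

Pass to the tube of $a$. This shifts $t$ by a constant and multiplies Fourier coefficients by $e^{O(|k|)}$. For our values of $t$, and $K=K_a(t)$, Cauchy's inequality gives
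$$|\hat U(k)|\le Ke^{-(t-C)|k|}\qquad(k_1>0).\tag{10}$$

*Growth of $v$.* Choose $z_0$ with $\operatorname{Im}z_0=-t$ and $|v_a^+(z_0)|=K$. If $v_a^+$ is a trigonometric polynomial, let $\nu$ be its top frequency and put $L=\sqrt t$. Otherwise put $\nu=(\log K_a)'(t)$, which tends to infinity, and $L=\nu^{-3/4}$. In both cases
$$|v(z_0-i\tau)|\asymp K_a(t+\tau)\asymp Ke^{\nu\tau}\qquad(|\tau|\le L)\tag{11}$$
as $t\to\infty$ outside a set of finite measure.

In the first case this is clear. In the second it is the Wiman–Valiron theorem in Macintyre's form ([Ma 1938], [BRS 2008]), applied to $v_a^+$ as a function of $w=e^{2\pi iz/\text{period}}$. That theorem states the following. Let $f$ be transcendental entire with maximum modulus $M(r)$, attained at $w_r$, and let $\nu(r)=d\log M/d\log r$. Then $f(w)\sim(w/w_r)^{\nu(r)}f(w_r)$ and $|f(w)|\sim M(|w|)$ for $|w-w_r|<r\nu(r)^{-2/3}$, as $r\to\infty$ outside a set of finite logarithmic measure.

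Every power of $\nu$ is $o(e^{\epsilon\nu L})$ for each $\epsilon>0$. By (11) with $\tau=-L$, it is also $o(K^\epsilon)$. Convexity of $\log K_a$ gives $\log K\le Ct\nu$.

*Norms.* Let $\|\cdot\|_\tau$ be the norm with weight $e^{\tau\max(k_1,0)+\delta|k'|}$, where $\delta=\delta_0/\nu$ and $\delta_0$ is small and fixed. Put
$$N=\max_{k_1>0}|\hat U(k)|e^{(t+L)k_1},\qquad D=\nu^2N.$$
Then $N\to\infty$. We claim that
$$\|\nabla v\|_t\le C\nu^2K,\qquad\|\nabla U\|_{t+L}\le CD,\qquad D=o(K).$$

The first bound follows from Cauchy's inequality at height $t+1/\nu$ and (11).

For the second, the frequencies of $U$ satisfy $k_1\le c|k|$ with $c<1$. By (10), the weighted coefficients with $k_1>0$ are at most $Ke^{-2\epsilon t|k|}$, for a fixed $\epsilon>0$. Those with $|k|\ge\log K/(\epsilon t)$ therefore contribute $O(1)$, as do the terms with $k_1\le0$. There remain $O(\nu)$ terms, all with $|k|\le C\nu$, and each contributes $O(\nu N)$.

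For the third, fix $c<c'<1$. Raising (10) to the power $c'$ and using the boundedness of $\hat U(k)$, we get $N\le CK^{c'}$.

By (3), we now have $\|F_r\|_t\le C(\nu^2K)^r$.

*Trajectories.* Start a solution of (8) at $z_*=z_0-iL$, with real $x'$ and $|p'|^2,|h|\le\epsilon K$, where $\epsilon$ is small and fixed. Follow it along the segment to $z_0$.

As long as $|p'|^2\le4\epsilon K$ and $|\operatorname{Im}x'|\le\delta$, relation (11) gives $|Q|\asymp Ke^{\nu\tau}$. Hence $\int|Q|^{-1/2}|dz|\le C/(\nu\sqrt K)$. So $x'$ moves by less than $\delta$, and $p'$ moves by $O(D/\sqrt K)=o(\sqrt K)$. The solution therefore reaches $z_0$, where $|p|\le C\sqrt K$.

It follows that $|\Phi_\pm(z_*)|\le C\nu^nK^{n/2}$, and the values of $B$ at $z_*$ are at most $C\nu^nK^{(n-1)/2}e^{-\nu L/2}$. Cauchy's inequality in $(p',h)$ gives $|B_0|\le C\nu^ne^{-\nu L/2}\to0$. So $B_0=0$.

We may now write $F_0=\tilde F(p_1^2,p')$. The function $S=\tilde F(p_1^2+2v,p')$ is an integral for the potential $v$. The homogeneous components of $G=F-S$ satisfy $G_0=0$ and
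$$\langle p,\partial_x\rangle G_r=\langle\nabla V,\partial_p\rangle G_{r-1}+\langle\nabla U,\partial_p\rangle S_{r-1}.$$
As in (3), we obtain $\|G_r\|_t\le CD(\nu^2K)^{r-1}$. So $|G|\le C\nu^nDK^{n/2-1}$ at the endpoint of the trajectory.

Along the trajectory, $S=\tilde F(Q_0-2U,p')$ changes by $O(DK^{n/2-1})$. At $z_*$ it has the same value for both signs in (8). Therefore $|\Phi_+-\Phi_-|\le C\nu^nDK^{n/2-1}$ at $z_*$. Cauchy's inequality now gives
$$|B_1(z_*,x')|\le C\nu^{n+2}Ne^{-\nu L/2}=o(N).$$
But for the frequency at which $N$ is attained, the left side of (9) is $N-O(1)$. This is a contradiction. ∎

Thus, in the tube of any end, all frequencies of $U$ have $k_1\le0$, and some have $k_1<0$.

**Lemma 9.** *For every end $a$, the function $v_a^+$ is a trigonometric polynomial.*

**Proof.** We use a theorem of Lewis, Rossi and Weitsman [LRW 1984]. For a transcendental entire function $f$, there is a path to infinity along which $\log|f(w)|/\log|w|\to\infty$ and $\int|f|^{-1/2}|dw|<\infty$.

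If the lemma fails, this gives a path on which $t=-\operatorname{Im}z\to\infty$, the function $|v|$ grows faster than any exponential in $t$, and $\int|v|^{-1/2}|dz|<\infty$. The functions $U$ and $\partial_{x'}U$ are bounded in a slightly narrower tube.

Start a solution of (8) far out on the path, with real $x'$ and $|p'|,|h|\le1$, and follow it back to a fixed distant point of the path. Its total displacement is small. Hence $\Phi_\pm$ are bounded, and $B=O(|v|^{-1/2})$ along the path.

So $B_0=0$. Apply (9) to a frequency of $U$ with $k_1<0$, for which $\hat U(\sigma k)=0$. We find that $|\hat U(k)|e^{tk_1}$ decays faster than any exponential, which is absurd. ∎

Let $\mu$ be the top frequency of $v_a^+$, and put $\alpha=\mu a$. For sums of exponentials, the next lemma is the integrality condition of [KT 1989].

**Lemma 10.** *We have $F_0\circ s_\alpha=F_0$ and $V(x+2\pi\alpha^\vee)=V(x)$.*

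**Proof.** Put $\zeta=e^{-i\mu z/2}$. The Fourier series in the tube become series in real powers of $\zeta$, with $v=g\zeta^{-2}+\cdots$ and with non-negative exponents in $U$. By (2), the exponents in $A$ and $B$ also form a discrete set bounded below. We must show that all exponents in $V$ are integers.

Let $b$ be the least exponent in $B$. By the first equation in (7), the exponents in $A$ are at least $\min(0,b)$. The left side of the second equation begins with a nonzero multiple of $(b-1)\zeta^{b-2}$. So $b=1$ or $b\ge2$. In particular $B_0=0$, which is the first assertion, and the exponents in $A$ are non-negative.

Eliminating $A_z$ from (7), we get
$$\partial_z\left(QB_z+\tfrac12Q_zB\right)-Y^2B=\langle\partial_{x'}U_z,\partial_{p'}\rangle A.$$
Its homogeneous components are
$$\left(Q_0\partial_z^2-\langle p',\partial_{x'}\rangle^2\right)B_r=\partial_z(2v\partial_z+v_z)B_{r-1}+\mathcal E_r.\tag{12}$$
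Here $\mathcal E_r$ is the sum of $\langle\partial_{x'}U_z,\partial_{p'}\rangle A_{r-1}$ and of terms linear in $B_{r-1},B_{r-2}$ whose coefficients are made from $U$ and its derivatives.

On $\zeta^\lambda e^{i\langle\kappa,x'\rangle}$, the operator on the left acts as multiplication by
$$\Delta(\lambda)=\langle\kappa,p'\rangle^2-\tfrac14\mu^2\lambda^2Q_0.$$
For $r=1$ and $\lambda>0$, the corresponding coefficient of $B_1$ is therefore
$$\text{const}\cdot\lambda\,\hat U(\lambda,\kappa)\,\frac{\langle\kappa,\partial_{p'}\rangle A_0}{\Delta(\lambda)},\tag{13}$$
where $\hat U(\lambda,\kappa)$ is the matching coefficient of $U$. By Lemma 5, it is nonzero whenever $\hat U(\lambda,\kappa)\ne0$.

*The leading terms.* Let $\lambda_1$ be the least positive exponent in $U$, and put $\lambda_r=\lambda_1-2(r-1)$. By induction, the exponents in $B_r$ and in $\mathcal E_{r+1}$ are at least $\lambda_r$. The coefficients $b_r$ of $\zeta^{\lambda_r}e^{i\langle\kappa,x'\rangle}$ in $B_r$ therefore satisfy
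$$\Delta(\lambda_{r+1})\,b_{r+1}=C_0\,\lambda_{r+1}(\lambda_r-1)\,b_r,\qquad C_0=-\tfrac12g\mu^2.\tag{14}$$
For some $\kappa\neq0$ we have $b_1\ne0$, while $B_r=0$ for large $r$. Hence $\lambda_R\in\{1,2\}$ for some $R$, and $\lambda_1$ is an integer. For this $\kappa$, we have $b_r\ne0$ exactly when $r\le R$.

*The first non-integer terms.* Suppose $V$ has a non-integer exponent. Let $\theta$ be the largest number such that the non-integer exponents of $U$ are at least $\lambda_1+\theta$, and those of $\zeta^2v$ are at least $\theta$. Then $\theta$ is positive and is not an integer. Let $\varepsilon$ be the coefficient of $\zeta^\theta$ in $\zeta^2v/g$.

By induction, using (12) and $A_z=-YB$, the non-integer exponents in $B_r$, $A_r$ and $\mathcal E_{r+1}$ are at least $\lambda_r+\theta$. The coefficients $b'_r$ of $\zeta^{\lambda_r+\theta}e^{i\langle\kappa,x'\rangle}$ in $B_r$ therefore satisfy
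$$\Delta(\lambda_{r+1}+\theta)\,b'_{r+1}=C_0(\lambda_{r+1}+\theta)\left[(\lambda_r+\theta-1)\,b'_r+\varepsilon\left(\lambda_r+\tfrac\theta2-1\right)b_r\right].\tag{15}$$

If $\varepsilon=0$, then $U$ contains the exponent $\lambda_1+\theta$, so $b_1'\ne0$ for some $\kappa$. By (15) no $b'_r$ vanishes, which is impossible.

So $\varepsilon\ne0$. Take $\kappa$ with $b_1\neq0$. Descending induction in (15) gives $b'_r=0$ for $r>R$. For $r\le R$ put $\rho_r=b'_r/(\varepsilon b_r)$. From (14) and (15),
$$(\lambda_r+\theta-1)\rho_r=-\left(\lambda_r+\tfrac\theta2-1\right)+\frac{\lambda_{r+1}(\lambda_r-1)}{\lambda_{r+1}+\theta}\cdot\frac{\Delta(\lambda_{r+1}+\theta)}{\Delta(\lambda_{r+1})}\,\rho_{r+1},$$
where the last term is absent for $r=R$.

Two facts follow. First, the rational function $\rho_1$ has poles only on the hypersurfaces $\Delta(\lambda_j)=0$, $2\le j\le R$. Second, on $Q_0=0$ the ratios of the $\Delta$'s equal $1$, so every $\rho_r$ is a negative number there. In particular $\rho_1\ne0$.

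By (13), however, $\rho_1$ is a constant multiple of $\Delta(\lambda_1)/\Delta(\lambda_1+\theta)$. It therefore has a pole on $\Delta(\lambda_1+\theta)=0$. The polynomials $\Delta(\lambda)$ with distinct $\lambda>0$ are irreducible and pairwise non-proportional, so this is a contradiction. ∎

By Lemma 10, the only frequencies in $v_a^+$ are $\mu$ and possibly $\mu/2$. Let $\mathcal B$ be the set of the vectors $\alpha$ for all ends. Lemmas 6 and 8–10 show that $V$ is of type (T). Necessity is proved.

**3.** Let $V$ be irreducible and of type (E) or (T), and let $\Gamma\subset\mathbb C^d$ be its group of periods. It is discrete, because $\Sigma$ spans $\mathbb R^d$.

The linear parts of the $s_M$ preserve $\Gamma$. For $\tau\in\Gamma$ and $\alpha\in\mathcal B$ we have $\langle\alpha,\tau\rangle\in2\pi\mathbb Z$, so $s_\alpha\tau=\tau-\langle\alpha,\tau\rangle\alpha^\vee\in\Gamma$. Thus $W$ preserves a lattice, and so is a Weyl group. It is irreducible because every line of the spectrum is a root line.

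For type (E) we use the classical case of the main theorem of Etingof, Felder, Ma and Veselov [EFMV 2011], specialized to real groups:

*Let an irreducible finite real reflection group $W$ act linearly on a compact complex torus $\mathbb C^d/\Gamma$. Let $V$ be a $W$-invariant meromorphic function on it, with polar parts $c_M\ell_M^{-2}$ along the reflection hypertori and no other poles. Then $H$ lies in a Poisson commutative algebra of polynomials in $p$, with coefficients meromorphic on the torus, whose leading forms are all the homogeneous $W$-invariants.*

The numbers $c_M$ are the parameters of their construction. They determine $V$ up to a constant by Liouville's theorem.

This applies to every $V$ of type (E). Products of reflections in parallel mirrors give a lattice of periods in each $\mathbb Ca_j$, so $\mathbb C^d/\Gamma$ is compact. Choose a polar mirror for each simple reflection of $W$, and put the origin at their common point. Then $V$ is $W$-invariant, and every polar $s_M$ lies in $\Gamma\rtimes W$. The resulting integrals are holomorphic wherever $V$ is, by the remark after Lemma 4.

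For type (T) we use a limit of the kind introduced by Inozemtsev [In 1989]; see also [KST 1999].

**Lemma 11.** *Up to a constant, every potential of type* (T) *is a limit, locally uniform outside its poles, of $\Gamma$-periodic potentials of type* (E) *with the same group $W$.*

**Proof.** Let $W_0$ be the group generated by the linear parts of the $s_M$. Choose the origin on one polar mirror for each simple reflection of $W_0$. Then $W_0$ preserves $V$, and hence preserves $\mathcal B$ and the coefficients in (5). Since $2\pi\beta^\vee\in\Gamma$, the number $\langle\alpha,\beta^\vee\rangle$ is an integer for $\alpha,\beta\in\mathcal B$, and it is even if $g'_\alpha\ne0$.

*The diagram.* Its *pole vertices* are the unit simple roots $\gamma$ of $W_0$. Its *exponential vertices* are the $\alpha\in\mathcal B$ with $\langle\alpha,\gamma\rangle\le0$ for all $\gamma$, one from each $W_0$-orbit. The angle between any two vertices has the form $\pi-\pi/m$.

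For two vertices of different kinds $m\neq3$, since otherwise $\alpha$ and $s_\gamma\alpha$ would form an acute angle. If $m=3$ for two exponential vertices, they have equal length and both have $g'=0$.

Let $T$ be large. Attach to the vertices the affine functions
$$u_\gamma=\langle\gamma,x\rangle,\qquad u_\alpha=\langle\alpha,x\rangle+iT-i\log g_\alpha,$$
and let $\hat W$ be the group generated by the reflections in the walls $u_j=0$. These reflections satisfy the Coxeter relations. On imaginary parts they act as the reflections in the faces of the Coxeter polyhedron $\{\operatorname{Im}u_j>0\}$. So $\hat W$ is the finite or affine Coxeter group of the diagram, and its linear part is $W$.

*The approximating potential.* Let $\psi_\gamma$ be the sum of the terms $c_M\ell_M^{-2}$ over the mirrors normal to $\gamma$. With $w=e^{iu_\alpha/2}$, put
$$\psi_\alpha=\frac{e^Tw^2+e^{T/2}g_\alpha^{-1/2}g'_\alpha\,w(1+w^2)}{(1-w^2)^2}.$$
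Each $\psi_j$ is $\Gamma$-periodic, is even about its wall and about each of its poles, and decays exponentially as $|\operatorname{Im}u_j|\to\infty$. Moreover,
$$\psi_\alpha\to g_\alpha e^{i\langle\alpha,x\rangle}+g'_\alpha e^{i\langle\alpha,x\rangle/2}\qquad(T\to\infty).$$

Every mirror of $\hat W$ is the image of a wall $u_j=0$ under some $\phi\in\hat W$. Attach to it the function $\psi_j\circ\phi^{-1}$. This is well defined for the following reasons. The functions $\psi_j$ are even. Two walls are conjugate only through a chain of edges with $m=3$. Along such an edge the two functions correspond, by the properties of the diagram noted above.

Let $V_T$ be the sum of these functions over all mirrors of $\hat W$. It is invariant under $\hat W$ and $\Gamma$. The reflection in each of its polar mirrors lies in the group they generate, so $V_T$ is reflective.

If $\hat W$ is affine, $V_T$ is of type (E). If $\hat W$ is finite, add to each term of $V_T$ its distinct translates by $iS\Gamma$. This gives potentials of type (E) that tend to $V_T$ as $S\to+\infty$.

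*The limit.* Write a positive root $\pm u_j\circ\phi^{-1}$ as a non-negative combination of the $u_i$. Let $\mathfrak n$ be the sum of its coefficients at the exponential vertices. On bounded sets, the imaginary part of the root is at least $\mathfrak n(T-C)-C$. In each direction, the values of $\mathfrak n$ lie in finitely many arithmetic progressions.

Every positive root is obtained from a simple one by simple reflections, each of which adds a positive multiple of a simple root. For a root conjugate to a pole vertex, it follows that $\mathfrak n=0$ exactly for the roots of $W_0$. For a root conjugate to an exponential vertex, $\mathfrak n\ge1$, with equality exactly for the $W_0$-images of the exponential vertices.

These two families of roots give the two sums in (5) in the limit. The remaining roots of the first kind contribute $O(e^{-c\mathfrak nT})$ each, with $c>0$. Those of the second kind contribute $O(e^{(T-\mathfrak n(T-C))/2})$ each, with $\mathfrak n>1$. Their total tends to zero. ∎

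We can now finish the proof. Let $d_n$ be the dimension of the space of $W$-invariant polynomials of degree at most $n$. By Lemmas 6 and 10, the leading form of every integral of $V$ is $W$-invariant. So the integrals of degree at most $n$ form a space of dimension at most $d_n$. For type (E), this bound is attained by commuting integrals.

For type (T), take the approximating potentials of Lemma 11. Each has a $d_n$-dimensional space of commuting integrals of degree at most $n$. By (3), an integral is determined by its mean value over $\mathbb T$, so we may choose bases whose mean values are orthonormal.

By (3) with the weight $e^{\delta|k|}$, these bases are uniformly bounded in a complex neighbourhood of $\mathbb T$. A subsequence converges to $d_n$ linearly independent commuting integrals of $V$.

In both cases, then, all integrals commute and their leading forms are all the homogeneous $W$-invariants. Since $d\ge2$, some invariant is not a multiple of a power of $\langle p,p\rangle$, and the corresponding integral is nontrivial. The theorem is proved. ∎

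## Appendix

The theorem applies to systems of different particles. Consider $N\ge3$ particles on a circle, with masses $m_i>0$ and nonconstant analytic pair potentials $u_{ij}(q_i-q_j)$. These may be complex-valued and all different. Meromorphic pair potentials are included after an imaginary shift of the $q_i$.

Removing the centre of mass gives an irreducible system with $d=N-1$. Its spectrum lies on the lines through the vectors $e_i-e_j$, where $\langle e_i,e_j\rangle=\delta_{ij}/m_i$.

**Corollary 12.** *If this system has a nontrivial polynomial integral of any degree, then all the masses are equal.*

**Proof.** The vectors $e_i-e_j$, $e_j-e_k$ and $e_k-e_i$ have sum zero and form obtuse angles, which add up to $2\pi$. By the theorem, each angle is an angle between roots of a Weyl group, and so is at least $2\pi/3$. Hence all three equal $2\pi/3$. The vectors then have equal lengths, which gives $m_i=m_j=m_k$. ∎

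## References

[AM 1982] Adler M. and van Moerbeke P., *Kowalewski's asymptotic method, Kac–Moody Lie algebras and regularization*, Comm. Math. Phys. **83**, 83–106.

[Bi 1987] Bialy M., *First integrals that are polynomial in momenta for a mechanical system on a two-dimensional torus*, Funct. Anal. Appl. **21**, 310–312.

[Bo 1976] Bogoyavlensky O.I., *On perturbations of the periodic Toda lattice*, Comm. Math. Phys. **51**, 201–209.

[BP 1996] Buchstaber V.M. and Perelomov A.M., *On the functional equation related to the quantum three-body problem*, Amer. Math. Soc. Transl. (2) **175**, 15–34.

[BRS 2008] Bergweiler W., Rippon P.J. and Stallard G.M., *Dynamics of meromorphic functions with direct or logarithmic singularities*, Proc. London Math. Soc. **97**, 368–400.

[Co 2017] Combot T., *Rational integrability of trigonometric polynomial potentials on the flat torus*, arXiv:1702.01432.

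[DKT 2012] Denisova N.V., Kozlov V.V. and Treshchev D.V., *Remarks on polynomial integrals of higher degrees for reversible systems with toral configuration space*, Izv. Math. **76**, 907–921.

[EFMV 2011] Etingof P., Felder G., Ma X. and Veselov A., *On elliptic Calogero–Moser systems for complex crystallographic reflection groups*, J. Algebra **329**, 107–129.

[In 1989] Inozemtsev V.I., *The finite Toda lattices*, Comm. Math. Phys. **121**, 629–638.

[KST 1999] Khastgir S.P., Sasaki R. and Takasaki K., *Calogero–Moser models IV: limits to Toda theory*, Prog. Theor. Phys. **102**, 749–776.

[KT 1988] Kozlov V.V. and Treshchev D.V., *On the integrability of Hamiltonian systems with toral position space*, Math. USSR Sb. **63** (1989), 121–139.

[KT 1989] Kozlov V.V. and Treshchev D.V., *Polynomial integrals of Hamiltonian systems with exponential interaction*, Math. USSR Izv. **34** (1990), 555–574.

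[LRW 1984] Lewis J., Rossi J. and Weitsman A., *On the growth of subharmonic functions along paths*, Ark. Mat. **22**, 109–119.

[Ma 1938] Macintyre A.J., *Wiman's method and the "flat regions" of integral functions*, Quart. J. Math. **9**, 81–88.

[Oc 1996] Ochiai H., *Commuting differential operators of rank two*, Indag. Math. **7**, 243–255.

[OO 2003] Ochiai H. and Oshima T., *Commuting differential operators with $B_2$ symmetry*, Funkcial. Ekvac. **46**, 297–336.

[OOS 1994] Ochiai H., Oshima T. and Sekiguchi H., *Commuting families of symmetric differential operators*, Proc. Japan Acad. Ser. A **70**, 62–66.

[OP 1981] Olshanetsky M.A. and Perelomov A.M., *Classical integrable finite-dimensional systems related to Lie algebras*, Phys. Rep. **71**, 313–400.

[Os 2007] Oshima T., *Completely integrable systems associated with classical root systems*, SIGMA **3**, 061.

[Ta 2004] Taniguchi K., *On the symmetry of commuting differential operators with singularities along hyperplanes*, Int. Math. Res. Not., No. 36, 1845–1867.
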